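\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem*{teo*}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{que}{Question}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\diag}{diag}

\title[A minimal diffeomorphism with positive entropy]{Entropy and dimension for a minimal $C^1$ diffeomorphism of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an area-preserving $C^1$ diffeomorphism of the two-torus which is minimal and has positive topological entropy. It has an ergodic hyperbolic measure whose lower local dimension is almost surely positive, and whose upper local dimension is almost surely at least $3/2$ times as large. In particular, Katok's theorem on periodic orbits, Young's dimension formula and the Eckmann--Ruelle conjecture, which hold when the derivative is H\"older continuous, all fail in class $C^1$.
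\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the consequences of positive entropy for a surface diffeomorphism $f$ whose derivative is only continuous. We consider two of them. One is the existence of periodic orbits. The other is the almost sure existence, for an ergodic invariant probability measure $\nu$, of the \emph{local dimension}
\begin{align*}
d(z)=\lim_{r\to0}\frac{\log\nu(B(z,r))}{\log r}.
\end{align*}
With slightly more regularity, both are classical.

\begin{teo}[Katok \cite{Kat80}, Young \cite{You82}]\label{classical}
Let $f$ be a $C^{1+\beta}$ diffeomorphism of a compact surface, $\beta>0$, and let $\nu$ be an ergodic measure with entropy $h_\nu>0$ and Lyapunov exponents $\lambda_1>0>\lambda_2$. Then $f$ has a periodic point with a transverse homoclinic orbit, and
\begin{align*}
d(z)=h_\nu\Big(\frac1{\lambda_1}-\frac1{\lambda_2}\Big)\quad\text{for $\nu$-almost every $z$.}
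\end{align*}
\end{teo}

In particular, such a map is never minimal. Rees \cite{Ree81} constructed a minimal \emph{homeomorphism} of $\T^2$ with positive entropy, and B\'eguin, Crovisier and Le Roux \cite{BCL07} developed her method into a general technique. Herman \cite{Her81} gave an analytic minimal example with positive entropy in dimension four. These results leave open whether a $C^1$ surface diffeomorphism with positive entropy can be minimal, or even free of periodic points.

There is a similar gap in dimension theory. Barreira, Pesin and Schmeling \cite{BPS99} proved the Eckmann--Ruelle conjecture: hyperbolic ergodic measures of $C^{1+\beta}$ diffeomorphisms are exact dimensional. The counterexample of Ledrappier and Misiurewicz \cite{LM85} has a zero exponent, and that of Pesin and Weiss \cite{PW96} is a H\"older homeomorphism.

Some parts of the $C^1$ theory are understood. Stable manifolds can fail to exist, as shown by Pugh \cite{Pug84} and by Bonatti, Crovisier and Shinohara \cite{BCS13}. Horseshoes can be found after a small perturbation of the map \cite{Gan02}, or under the assumption of a dominated splitting \cite{Gel16}. To our knowledge, neither conclusion of Theorem \ref{classical} has been decided for general $C^1$ diffeomorphisms. We show that both fail.

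\begin{teo*}
There is a minimal area-preserving $C^1$ diffeomorphism of $\T^2$ with an ergodic hyperbolic measure which has positive entropy and is not exact dimensional.
\end{teo*}

Our dimension estimate parallels an idea from the work of P\'erez \cite{Per18} on Gibbs measures with infinite entropy for Gauss-like maps. There a single digit can outweigh all the digits before it. A cylinder, its parent and the union of its neighbouring cylinders then have different sizes on a logarithmic scale, and testing the measure at these radii separates the lower local dimension from the upper one. A diffeomorphism has finite entropy, and here the large digits occur in its return maps. At stage $k$ the return time is $q_k$, and one digit takes exponentially many values in $q_k$. All the cylinders of this digit are packed into a cluster which is exponentially thinner than the parent cylinder. This separates the two local dimensions.

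The clustering is also what produces entropy. Since a whole cluster fits inside any parent cylinder, we can send it to whichever one we like. To avoid periodic orbits, each stage runs an expanding Markov map for half of the time and undoes it during the other half. Undoing a map normally repeats its itinerary, which would halve the entropy at every stage. We therefore build two copies of each stage, with the same cylinders and the same derivative. A digit is a pair of symbols, and each copy makes one symbol of the pair visible. The next stage runs forwards through one copy and backwards through the other, so that both halves carry new information.

Several ingredients are borrowed. The map is a limit of conjugates of a translation, as in Anosov and Katok \cite{AK70}. The conjugacies are supported on towers over a fixed translation, as in \cite{Ree81,BCL07}. Rapidly oscillating $C^1$-small shears go back to Newhouse \cite{New78}. The use of a small change of angle to alter a long product of derivatives comes from the Ma\~n\'e--Bochi argument \cite{Boc02}; we use it to prevent a cancellation instead of creating one. Minimality comes from skew products of the kind studied by Furstenberg \cite{Fur61}.

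Section \ref{sec:not} fixes notation and states the results. Section \ref{sec:tow} describes the structure that is reproduced at every stage, and section \ref{sec:ind} carries out the inductive step. We prove minimality in section \ref{sec:min}, and estimate the entropy and the dimensions in sections \ref{sec:ent} and \ref{sec:dim}. The last section lists some questions.

\section{Notation and statement of main results}\label{sec:not}

\subsection{The class of maps}
We write $\T=\R/\Z$ and give $\T^2$ its flat metric. A diffeomorphism is \emph{area-preserving} if its Jacobian determinant is $1$, and \emph{minimal} if it has no proper non-empty closed invariant set. A set is \emph{$r$-separated} if its distinct points are at distance at least $r$. All constants implied by $O(\cdot)$ are absolute.

\subsection{Entropy and Lyapunov exponents}\label{ssec:ent}
An ergodic measure is \emph{hyperbolic} if none of its Lyapunov exponents is zero. Besides the variational principle and the ergodic decomposition of entropy, we use three standard results.

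\emph{Ruelle's inequality} \cite{Rue78} states that, for a $C^1$ map of a compact manifold, the entropy of an ergodic measure is at most the sum of its positive exponents.

The \emph{Brin--Katok formula} \cite{BK83} states that, for an ergodic measure $\nu$ of such a map $f$ and almost every $z$,
\begin{align*}
h_\nu=\lim_{r\to0}\liminf_{n\to\infty}-\frac1n\log\nu\Big(\bigcap_{j<n}f^{-j}B(f^jz,r)\Big).
\end{align*}

The third result is the estimate in Misiurewicz's proof of the variational principle \cite[proof of Theorem 8.6]{Wal82}. Let $g$ be a measurable map, $\mathcal P$ a finite partition, and $\mathcal P_g^r=\bigvee_{j<r}g^{-j}\mathcal P$. For a probability measure $\eta$ put $\bar\eta=\frac1q\sum_{j<q}g^j_*\eta$, and let $\mathsf H$ denote Shannon entropy. Then for $1<r<q$,
\begin{align}\label{mis}
\frac1r\mathsf H_{\bar\eta}(\mathcal P^r_g)\ge\frac1q\mathsf H_\eta(\mathcal P^q_g)-\frac{2r}q\log\#\mathcal P.
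\end{align}

\subsection{Hausdorff and packing dimension}
The \emph{lower} and \emph{upper local dimensions} of $\nu$ are
\begin{align*}
\underline d(z)=\liminf_{r\to0}\frac{\log\nu(B(z,r))}{\log r},\qquad
\overline d(z)=\limsup_{r\to0}\frac{\log\nu(B(z,r))}{\log r}.
\end{align*}
The measure is \emph{exact dimensional} if they agree and are constant almost everywhere. Both functions are invariant under a bi-Lipschitz map preserving $\nu$. For an ergodic measure of a surface diffeomorphism they are therefore almost surely equal to constants $\underline d\le\overline d\le2$. These constants are the Hausdorff dimension $\dim_H\nu$ and the packing dimension $\dim_P\nu$ (see \cite[Chapter 10]{Fal97}).

\subsection{Main results}

\begin{teo}\label{main1}
There is an area-preserving $C^1$ diffeomorphism $f$ of $\T^2$ which is minimal and has positive topological entropy.
\end{teo}

\begin{teo}\label{main2}
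The map $f$ can be chosen to have an ergodic hyperbolic measure $\nu$ with $h_\nu>0$ and
\begin{align*}
0<\tfrac32\dim_H\nu\le\dim_P\nu.
\end{align*}
In particular, the local dimension of $\nu$ fails to exist almost everywhere.
\end{teo}

\begin{coro}\label{disc}
There is an area-preserving $C^1$ diffeomorphism of the closed disc with positive topological entropy and exactly one periodic point. Every compact surface has a $C^1$ diffeomorphism with a measure as in Theorem \ref{main2}.
\end{coro}

\section{Towers and channels}\label{sec:tow}

\subsection{The parameters}
Fix a large integer $q_0$ and put $p_0=1$. Choose integers inductively so that
\begin{align*}
p_{k+1}q_k-p_kq_{k+1}=1,\qquad q_k^5\le q_{k+1}\le2q_k^5.
\end{align*}
This is possible because $p_k$ and $q_k$ are coprime. Let $\alpha=\lim p_k/q_k$. The numbers $\theta_k=q_k\alpha-p_k=q_k\sum_{j\ge k}(q_jq_{j+1})^{-1}$ satisfy
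\begin{align}\label{theta}
q_{k+1}^{-1}<\theta_k\le q_{k+1}^{-1}+q_{k+1}^{-2},
\end{align}
so $\alpha$ is irrational. Let $R(x,y)=(x+\alpha,y)$. Define
\begin{gather*}
\kappa_k=2^{-k-10},\qquad a_k=q_{k+1}/q_k,\qquad n_k=\lceil(\tfrac12-11\kappa_k)a_k\rceil,\\
N_0=2,\quad N_{k+1}=N_k^{2n_k},\qquad L_0=e^{2q_0},\quad L_{k+1}=q_k^2(L_k/q_k)^{2n_k},\qquad w_k=L_k^{-1.1}.
\end{gather*}

\begin{lema}\label{growth}
If $q_0$ is large, then $L_k\ge e^{q_k}$ and $2^{0.9q_k/q_0}\le N_k\le L_k^{0.1}$ for all $k$.
\end{lema}

\begin{proof}
Let $P_k=\prod_{i<k}2n_i$, so that $N_k=2^{P_k}$. Since
\begin{align}\label{fill}
2n_iq_i\ge(1-22\kappa_i)q_{i+1},
\end{align}
we have $P_k\ge0.9q_k/q_0$. If $L_i\ge e^{q_i}$ for all $i<k$, then
\begin{align*}
\log L_k\ge2q_0P_k\prod_{i<k}\Big(1-\frac{\log q_i}{q_i}\Big)\ge\tfrac32q_0P_k\ge\max\{q_k,10\log N_k\}.
\end{align*}
The result follows by induction.
\end{proof}

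Since $q_k\ge q_0^{5^k}$, a large $q_0$ makes a given power of $\kappa_k^{-1}\log q_k$ negligible compared with a given positive power of $q_k$, for all $k$ at once. In the same way, powers of $q_k$ are negligible compared with positive powers of $L_k$. We make finitely many such comparisons below, and take $q_0$ large enough for all of them.

\subsection{The towers}
Let
\begin{align*}
I_k=\Big[-\frac{\kappa_k}{q_k},\frac{1-2\kappa_k}{q_k}\Big],\qquad A_k=I_k\times\T.
\end{align*}
For $0<j<q_k$, the distance from $j\alpha$ to $\Z$ exceeds $1/q_k-\theta_k>|I_k|$. Hence the \emph{levels} $R^jA_k$, $0\le j<q_k$, are pairwise disjoint.

For $e\in\{0,1\}$, let $Q_k^e\subset A_k$ be the square with centre $o^e_k$ and half-side $\rho_k$, and let $J^e_k$ be an interval slightly shorter than its base:
\begin{align*}
o_k^e=\Big(\frac{2e+1}{4q_k},0\Big),\qquad\rho_k=\frac{\frac14-3\kappa_k}{q_k},\qquad
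J_k^e=\Big[\frac{\frac e2+4\kappa_k}{q_k},\frac{\frac{e+1}2-4\kappa_k}{q_k}\Big].
\end{align*}
The \emph{normalized coordinates} of $z\in Q_k^e$ are $(z-o_k^e)/\rho_k\in[-1,1]^2$. Points over $J_k^e$ have first normalized coordinate at most $1-4\kappa_k$ in absolute value. This change of coordinates does not affect derivatives of maps of the square.

Fix a smooth function $\chi\colon\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. The function $\varphi_k(x)=\chi(2q_kx/\kappa_k-3)$ is supported in $(\kappa_k/q_k,2\kappa_k/q_k)$, and we regard it as a function on $\T$. Put
\begin{align*}
T_k(x,y)=\Big(x,\ y+\sum_{0\le j<q_k}\varphi_k(x-j\alpha)\Big).
\end{align*}
This map is the identity on $R^jQ_k^e$ for $0\le j<q_k$. It is needed only for minimality.

\subsection{Local perturbations}
For a smooth compactly supported function $K$ on $\R^2$, let $\Phi_K$ be the time-one map of the vector field $(\partial_yK,-\partial_xK)$. It preserves area, and $M\Phi_KM^{-1}=\Phi_{K\circ M^{-1}}$ for $M\in SL_2(\R)$. By Gronwall's inequality,
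\begin{align}\label{gron}
\|D\Phi_K^{\pm1}-\Id\|_\infty\le2\|D^2K\|_\infty\qquad\text{if }\|D^2K\|_\infty\le1.
\end{align}

We use two families of such maps, both supported in $(-1,1)^2$. For $|t|\le1$, the \emph{vertical shear} $V_t$ is given by $K=-\frac t2x^2\chi(x)\chi(y)$. It satisfies
\begin{align*}
V_t(x,y)=(x,y+tx)\qquad\text{on }[-\tfrac14,\tfrac14]^2.
\end{align*}
Next, let $\chi_k$ be a cutoff supported in $(-1,1)$, equal to $1$ for $|x|\le1-4\kappa_k$, with $C^2$ norm $O(\kappa_k^{-2})$. For $0<s<1$, the \emph{squeeze} $E_{k,s}$ is given by $K=(\log s)xy\chi_k(x)\chi(y)$. It satisfies $E_{k,s}^j=E_{k,s^j}$ and
\begin{align}\label{squeeze}
E_{k,s}(x,y)=(sx,y/s)\qquad\text{if }|x|\le1-4\kappa_k,\ |y|\le s/2.
\end{align}

\subsection{The inductive structure}
The \emph{channel} of stage $k$, type $e$ and height $c$ is the thin rectangle
\begin{align*}
C_k^e(c)=J_k^e\times[c-w_k,c+w_k].
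\end{align*}
Channels play the role of cylinders. Put $\delta=w_0$.

\begin{defi}\label{stage}
A \emph{structure of stage $k$} consists of a smooth area-preserving diffeomorphism $H_k$ of $\T^2$, a set $Y_k$, an integer $0<m_k<q_k$ and a matrix $B_k\in SL_2(\R)$. Writing $f_k=H_kRH_k^{-1}$, we require the following.
\begin{enumerate}[(a)]
\item $H_k(x,y)=(x,y+\varphi_k(x))$ on $A_k$.
\item $0\in Y_k\subset[0,q_k^{-9}]$, the set $Y_k$ is $3w_k$-separated, and $\#Y_k=N_k$.
\item On each channel $C_k^e(c)$, $c\in Y_k$, the map $f_k^{m_k}$ is affine with linear part $B_k\diag(L_k^{-1},L_k)$. Moreover $\|B_k\|\le q_k^{1/4}$.
\item For distinct $c,\tilde c\in Y_k$ there are $e\in\{0,1\}$ and $0\le t<q_k$ such that the sets $f_k^tC_k^e(c)$ and $f_k^tC_k^e(\tilde c)$ are at distance at least $\delta$.
\end{enumerate}
A \emph{$k$-block} is a sequence $(z_t)_{0\le t<q_k}$ such that, for some $e$ and some $c\in Y_k$, we have $z_t\in f_k^tC_k^e(c)$ for all $t$.
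\end{defi}

By (a), $H_k$ is the identity on $J_k^e\times\T$ and on $[-\kappa_k/q_k,\kappa_k/q_k]\times\T$. The latter set contains $A_{k+1}$.

A structure of stage $0$ exists. Let $h$ act as $E_{0,1/L_0}$ on each square $RQ_0^e$, in translated normalized coordinates, and as the identity elsewhere. Take $H_0=hT_0$, $Y_0=\{0,3w_0\}$, $m_0=1$ and $B_0=\Id$. Conditions (a) and (b) are clear. Condition (c) follows from \eqref{squeeze}, since $4w_0\le\rho_0/(2L_0)$. Condition (d) holds with $t=0$.

\begin{prop}\label{step}
Given a structure of stage $k$, there are a structure of stage $k+1$ and a compact set $Z_k\subset J_k^0\times\T$ with the following properties.
\begin{enumerate}[(i)]
\item $f_{k+1}=\gamma_k f_k$, where $\gamma_k$ fixes the origin and $\|D\gamma_k-\Id\|_\infty=O(q_k^{-1/2})$.
\item $H_k^{-1}H_{k+1}$ preserves each level $R^jA_{k+1}$, $0\le j<q_{k+1}$, fixes its points $R^j(0,y)$, and is the identity outside these levels.
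\item Every $(k+1)$-block contains $2n_k$ disjoint runs of consecutive terms which are $k$-blocks, and at least $n_k$ of its terms lie in $Z_k$.
\item There are $2n_k$ sets, each $3w_k$-separated, such that every point of $Z_k$ is within distance $L_k^{-1.7}$ of one of them.
\end{enumerate}
\end{prop}

\section{The inductive step}\label{sec:ind}

In this section we prove Proposition \ref{step}. We omit the index $k$, and mark objects of stage $k+1$ with a prime. Put
\begin{align*}
\varepsilon=\frac1q,\qquad\Delta=L^{-2},\qquad\Lambda=\frac{\varepsilon^2}\Delta,\qquad\tau=\frac\varepsilon{\Lambda-1},\qquad\sigma=\frac{(\Lambda-1)^2}{\varepsilon\Lambda}.
\end{align*}
Then $L'=\Lambda^n/\varepsilon^2$, and
\begin{align}\label{const}
\Lambda\tau=\varepsilon+\tau\in[\varepsilon,2\varepsilon],\qquad\sigma\tau=1-\Lambda^{-1},\qquad\sigma\le\frac\Lambda\varepsilon=\frac\varepsilon\Delta,\qquad N^2\Delta\le L^{-1.8}.
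\end{align}

\subsection{A Markov map with large digits}
Fix $e\in\{0,1\}$ and work in the normalized coordinates of $Q'^e$. For $c\in Y$ write $\hat c=c/\rho'$. Since $\rho'\ge1/(10q^5)$, we have $0\le\hat c\le\varepsilon^3$.

A \emph{digit} is an integer $d\in\{0,\dots,N^2-1\}$. Fix a bijection $d\mapsto(\pi_0(d),\pi_1(d))$ from the digits onto $Y\times Y$, the same for both values of $e$. For each $c\in Y$ and each digit $d$, put
\begin{gather*}
y_{c,d}=\hat c+d\Delta,\qquad b_{c,d}=\frac{\widehat{\pi_e(d)}-y_{c,d}}{\Lambda\tau},\\
K_{c,d}(x,y)=\Delta\,\chi(x)\chi(2v)\big(\tfrac12\sigma\Delta v^2+b_{c,d}v\big),\qquad\text{where }v=\frac{y-y_{c,d}}\Delta.
\end{gather*}
Note that $|b_{c,d}|\le2\varepsilon^2$. The functions $K_{c,d}$ have disjoint supports. For fixed $c$, all $N^2$ supports lie in the strip $|y-\hat c|<N^2\Delta$, which is much thinner than the strip $|y-\hat c|\le w/\rho'$ of the old channel. Let $S=\Phi_K$, where $K=\sum_{c,d}K_{c,d}$.

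The map $S$ has a very large derivative, but it becomes a small perturbation after the channels have been stretched.

\begin{lema}\label{fast}
With $M=B\diag(L^{-1},L)$, we have $\|M\,DS^{\pm1}M^{-1}-\Id\|_\infty=O(q^{-1/2})$.
\end{lema}

\begin{proof}
Since $\sigma\Delta\le\varepsilon$ and $|b_{c,d}|\le\varepsilon$, we can write $K_{c,d}=\varepsilon L^{-2}F(x,v)$ with $\|F\|_{C^2}=O(1)$. Composing with $\diag(L,L^{-1})$ gives the function $\varepsilon L^{-2}F(Lx,Ly-L^2y_{c,d})$, whose Hessian is $O(\varepsilon)$. Now apply \eqref{gron}. Conjugating by $B$ costs a further factor $\|B\|^2\le q^{1/2}$.
\end{proof}

Let $\xi=y+\tau x$. In this coordinate $V_\varepsilon S$ acts as a piecewise linear expanding map, which sends the branch with digit $d$ to the height $\pi_e(d)$.

\begin{lema}\label{markov}
On the rectangle $|x|\le\frac18$, $|y-y_{c,d}|\le\Delta/4$, the map $S$ preserves $y$, and $V_\varepsilon S$ is given in the coordinates $(x,\xi)$ by
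\begin{align*}
\tilde x=\Lambda^{-1}x+\sigma(\xi-y_{c,d})+b_{c,d},\qquad\tilde\xi=\widehat{\pi_e(d)}+\Lambda(\xi-y_{c,d}).
\end{align*}
\end{lema}

\begin{proof}
All cutoffs equal $1$ along the trajectories involved. Hence $S(x,y)=(\tilde x,y)$ with $\tilde x=x+\sigma(y-y_{c,d})+b_{c,d}$. After applying $V_\varepsilon$ we have $\tilde\xi=y+(\varepsilon+\tau)\tilde x=y+\Lambda\tau\tilde x$. Substitute $y=\xi-\tau x$ and use $\sigma\tau=1-\Lambda^{-1}$.
\end{proof}

\subsection{The new channels}
For $-q^2\le l\le n$ define
\begin{align*}
G_l=\begin{cases}E_{k+1,s}\text{ with }s=\varepsilon^{2/q^2},&l<0,\\ V_{-\tau},&l=0,\\ V_\varepsilon,&l>0,\end{cases}
\qquad
S_l=\begin{cases}S,&0\le l<n,\\ \mathrm{id},&\text{otherwise},\end{cases}
\end{align*}
and let $U_l=G_lS_{l-1}G_{l-1}\cdots S_{-q^2}G_{-q^2}$. The Hamiltonian of each squeeze has Hessian $O(\kappa^{-2}q^{-2}\log q)=O(\varepsilon)$. Thus \eqref{gron} gives
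\begin{align}\label{slow}
\|DG_l^{\pm1}-\Id\|_\infty=O(\varepsilon)\qquad\text{for all }l.
\end{align}
We make these definitions on both squares $Q'^0$ and $Q'^1$. Extending by the identity, we regard $G_l$, $S_l$ and $U_l$ as diffeomorphisms of $A'$.

Let $Y'$ be the set of numbers
\begin{align}\label{heights}
c'=\rho'\varepsilon^2\Delta\sum_{i=1}^nd_i\Lambda^{1-i},
\end{align}
where $d_1,\dots,d_n$ are digits. Since $(L')^{0.1}\ge L^3\ge L^2/\rho'$, we have
\begin{align}\label{width}
w'\le\rho'\Delta/L'=\rho'\varepsilon^2\Delta\Lambda^{-n}.
\end{align}
As $N^2\le\Lambda/4$, different sequences of digits give values of $c'$ which differ by at least $\frac12\rho'\varepsilon^2\Delta\Lambda^{1-n}\ge3w'$. Hence $\#Y'=N^{2n}=N'$. Also $0\in Y'\subset[0,2N^2\Delta]\subset[0,(q')^{-9}]$. This proves condition (b) of Definition \ref{stage}.

\begin{lema}\label{itin}
Let $c'$ be given by \eqref{heights} and let $z\in C'^e(c')$. Put $c_0=0$ and $c_l=\pi_e(d_l)$ for $1\le l\le n$. Let $(x_l,y_l)$ be the normalized coordinates of $U_lz$.
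\begin{enumerate}[(1)]
\item For $0\le l\le n$, the points $U_lz$ and $S_lU_lz$ have the same second coordinate, and $|y_l-\hat c_l|\le3N^2\Delta$.
\item For $1\le l\le n$, we have $\big|x_l-(\hat c_l-\hat c_{l-1})/(\Lambda\tau)\big|\le4N^2\Delta/\varepsilon$.
\item $U_n$ is affine on $C'^e(c')$ with linear part $B'\diag(1/L',L')$. The matrix $B'\in SL_2(\R)$ does not depend on $e$ or $c'$, and $\|B'\|\le(q')^{1/4}$.
\end{enumerate}
\end{lema}

\begin{proof}
By \eqref{width}, the normalized coordinates $(x,y)$ of $z$ satisfy $y=\varepsilon^2\Delta r_0$, where
\begin{align*}
r_l=\sum_{l<i\le n}d_i\Lambda^{l+1-i}+\zeta\Lambda^{l-n}
\end{align*}
for some $|\zeta|\le1$. We have $|r_l|\le2N^2$, and $r_l=d_{l+1}+r_{l+1}/\Lambda$ for $l<n$. Put $\xi_l=y_l+\tau x_l$. We claim that
\begin{align}\label{claim}
\xi_l=\hat c_l+\Delta r_l,\qquad|x_l|\le2\varepsilon^2\qquad(0\le l\le n).
\end{align}

By \eqref{squeeze}, the $q^2$ squeezes send $(x,y)$ to $(\varepsilon^2x,y/\varepsilon^2)$. Applying $V_{-\tau}$ gives $(x_0,\xi_0)=(\varepsilon^2x,y/\varepsilon^2)$. This is \eqref{claim} for $l=0$.

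Suppose that \eqref{claim} holds for some $l<n$, and let $y_*=y_{c_l,d_{l+1}}$. Then
\begin{align*}
\xi_l-y_*=\Delta r_{l+1}/\Lambda,\qquad\tau|x_l|\le4\varepsilon\Delta,
\end{align*}
so $|y_l-y_*|\le\Delta/4$. Lemma \ref{markov} applies and gives $\xi_{l+1}=\hat c_{l+1}+\Delta r_{l+1}$. It also gives
\begin{align*}
\Big|x_{l+1}-\frac{\hat c_{l+1}-\hat c_l}{\Lambda\tau}\Big|\le\frac{|x_l|}\Lambda+\frac{\sigma\Delta|r_{l+1}|}\Lambda+\frac{d_{l+1}\Delta}{\Lambda\tau}\le2\Delta+\frac{3N^2\Delta}\varepsilon\le\frac{4N^2\Delta}\varepsilon.
\end{align*}
In particular $|x_{l+1}|\le\varepsilon^2+4N^2\Delta/\varepsilon\le2\varepsilon^2$. This proves \eqref{claim}, and with it (1) and (2).

The branch used at each step is the same for all $z\in C'^e(c')$. Hence $U_n$ is affine on this channel, with linear part
\begin{align*}
\begin{pmatrix}1&0\\-\tau&1\end{pmatrix}
\begin{pmatrix}\Lambda^{-1}&\sigma\\0&\Lambda\end{pmatrix}^n
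\begin{pmatrix}\varepsilon^2&0\\0&\varepsilon^{-2}\end{pmatrix}
=\begin{pmatrix}1&0\\-\tau&1\end{pmatrix}
\begin{pmatrix}1&\omega\\0&1\end{pmatrix}
\begin{pmatrix}1/L'&0\\0&L'\end{pmatrix},
\end{align*}
where $\omega=\sigma\Lambda^{-1}\sum_{0\le i<n}\Lambda^{-2i}\le2q$. Let $B'$ be the product of the first two matrices on the right. Then $\|B'\|\le6q\le(q')^{1/4}$.
\end{proof}

\subsection{The new conjugacy}
The map $R^{iq}$ is the translation by $(i\theta,0)$. By \eqref{theta}, we have $I'+i\theta\subset[(i-1)/q',(i+2)/q']$ for $0\le i\le a$. Therefore
\begin{align}\label{passes}
R^{iq}A'\subset J^e\times\T\qquad\text{for all integers }i\in\mathcal I^e=\big[(\tfrac e2+5\kappa)a,(\tfrac{e+1}2-5\kappa)a\big].
\end{align}
The intervals $\mathcal I^e$ have length $(\frac12-10\kappa)a\ge n+q^2+3$. We can thus choose integers $i_0$ and $i_0^*$ so that, writing $i_l=i_0+l$ and $i_l^*=i_0^*-l$,
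\begin{align*}
i_l\in\mathcal I^0,\qquad i_l^*,\ i_l^*+1\in\mathcal I^1\qquad(-q^2\le l\le n).
\end{align*}
For $0\le j<q'$ define diffeomorphisms $g_j$ of $A'$ by
\begin{align*}
g_{i_lq}=G_l,\qquad g_{i_lq+m}=S_l,\qquad g_{i_l^*q+m}=S_l^{-1},\qquad g_{(i_l^*+1)q}=G_l^{-1},
\end{align*}
and $g_j=\mathrm{id}$ for all other $j$. Let $u_j=g_j\cdots g_0$. The second half of this list undoes the first half in reverse order. Hence $u_0=u_{q'-1}=\mathrm{id}$, and
\begin{align}\label{states}
u_{i_lq}=U_l,\qquad u_{i_lq+t},\ u_{i_l^*q+t}\in\{U_l,S_lU_l\}\qquad(0\le t<q).
\end{align}

Let $h$ be equal to $R^ju_jR^{-j}$ on each level $R^jA'$, and to the identity elsewhere. It is smooth and area-preserving. We define
\begin{align*}
H'=HhT',\qquad m'=i_nq.
\end{align*}

\begin{proof}[Proof of Proposition \ref{step}]
Property (ii) is clear from the definition of $hT'$. Condition (a) holds because $H$ and $h$ are the identity on $A'$. We have already checked (b).

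\emph{Itineraries.} Let $z\in C'^e(c')$. Then $H'z=z$, and $T'$ fixes $R^jz$ for $0\le j<q'$, so $(f')^jz=HR^ju_jz$. Suppose that $j=iq+t$ with $i\in\mathcal I^0\cup\mathcal I^1$ and $0\le t<q$. By \eqref{passes}, $H$ fixes $R^{iq}u_jz$, and so
\begin{align}\label{orbit}
(f')^{iq+t}z=f^t\big(R^{iq}u_{iq+t}z\big).
\end{align}
In particular $(f')^{m'}=R^{m'}U_n$ on the new channels, and (c) follows from Lemma \ref{itin}(3). Since $3N^2\Delta\rho'\le w$, equations \eqref{passes}--\eqref{orbit} and Lemma \ref{itin}(1) also give
\begin{align}\label{nest}
(f')^{i_lq+t}C'^e(c')\subset f^tC^0(\pi_e(d_l)),\qquad
(f')^{i_l^*q+t}C'^e(c')\subset f^tC^1(\pi_e(d_l))
\end{align}
for $1\le l\le n$ and $0\le t<q$.

\emph{Separation.} Let $c'\ne\tilde c'$ in $Y'$ have digits $(d_l)$ and $(\tilde d_l)$. There are $l$ and $e$ with $\pi_e(d_l)\ne\pi_e(\tilde d_l)$. By (d) at stage $k$, the old channels at these two heights are $\delta$ apart at some time $t$, for at least one of the two types. By \eqref{nest}, the channels $C'^e(c')$ and $C'^e(\tilde c')$ pass simultaneously through these heights in both types. They are therefore $\delta$ apart at time $i_lq+t$ or at time $i_l^*q+t$. This proves (d).

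\emph{The set $Z_k$.} Let $Z_k$ be the union of the sets $(f')^{i_lq}C'^e(c')$ over $1\le l\le n$, $e\in\{0,1\}$ and $c'\in Y'$. It is compact. By \eqref{nest}, it lies in $J^0\times\T$ and property (iii) holds. For given $l$ and $e$, Lemma \ref{itin} and \eqref{orbit} show that these sets lie within $5N^2\Delta/\varepsilon\le L^{-1.7}$ of
\begin{align*}
R^{i_lq}(o'^e)+\Big\{\Big(\frac{\tilde c-c}{\Lambda\tau},\ \tilde c\Big):c,\tilde c\in Y\Big\}.
\end{align*}
This set is $3w$-separated, because $Y$ is and $\Lambda\tau\le1$. This proves (iv).

\emph{Size of the perturbation.} Since $u_0=u_{q'-1}=\mathrm{id}$, we have $hRh^{-1}=gR$, where $g$ equals $R^jg_jR^{-j}$ on $R^jA'$ and is the identity elsewhere. A telescoping sum gives $T'R(T')^{-1}=\tilde gR$, where
\begin{align*}
\tilde g(x,y)=\big(x,\ y+\varphi_{k+1}(x)-\varphi_{k+1}(x-\theta_{k+1})\big).
\end{align*}
The map $\tilde g$ is supported in $A'$, so it commutes with $Hh$. Thus $f'=\gamma f$ with $\gamma=\tilde g\,HgH^{-1}$, and $\gamma$ fixes the origin. By \eqref{theta},
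\begin{align*}
\|D\tilde g-\Id\|_\infty=O(\theta_{k+1}q_{k+1}^2\kappa^{-2})=O(\varepsilon).
\end{align*}

On $HR^jA'$ we have $HgH^{-1}=W_jg_jW_j^{-1}$, where $W_j=HR^j|_{A'}$. There are two cases with $g_j\ne\mathrm{id}$.

\textbf{Case 1:} $g_j=G_l^{\pm1}$. Here $j=iq$ with $i\in\mathcal I^0\cup\mathcal I^1$, so $W_j$ is a translation by \eqref{passes}. The derivative of $W_jg_jW_j^{-1}$ is $\Id+O(\varepsilon)$ by \eqref{slow}.

\textbf{Case 2:} $g_j=S^{\pm1}$. Here $j=iq+m$ with $i\in\mathcal I^0\cup\mathcal I^1$, so $W_j=f^mR^{iq}$. The map $R^{iq}$ sends the support of $S$ into the old channels. By (c), $DW_j=M$ on this support, whichever type of channel is involved. The derivative of $W_jg_jW_j^{-1}$ is $\Id+O(q^{-1/2})$ by Lemma \ref{fast}.

This proves (i).
\end{proof}

\section{Minimality}\label{sec:min}

Apply Proposition \ref{step} repeatedly, starting from stage $0$. By (i), the map $\gamma_k$ moves points by $O(q_k^{-1/2})$, and
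\begin{align*}
\|Df_{k+1}-Df_k\|_\infty=O(q_k^{-1/2})\|Df_k\|_\infty.
\end{align*}
Since $\sum q_k^{-1/2}<\infty$, the maps $f_k$ converge in the $C^1$ topology. From now on $f$ denotes their limit. It has Jacobian $1$ and degree $1$, so it is an area-preserving $C^1$ diffeomorphism.

Let $\Psi_k\colon\T^2\to\T$ be the first coordinate of $H_k^{-1}$, so that $\Psi_k\circ f_k=\Psi_k+\alpha$. By (ii), $\Psi_{k+1}$ is uniformly within $1/q_{k+1}$ of $\Psi_k$. Hence $\Psi_k$ converges to a continuous map $\Psi$ with
\begin{align}\label{semi}
\Psi\circ f=\Psi+\alpha,\qquad\operatorname{dist}(\Psi(z),\Psi_k(z))\le2/q_{k+1}.
\end{align}
In particular $f$ has no periodic points.

\begin{prop}\label{minimal}
The map $f$ is minimal.
\end{prop}

\begin{proof}
We first show that $\Psi^{-1}(0)=\{0\}\times\T$. Every $H_k$ fixes this circle pointwise, so $\Psi$ vanishes on it. Conversely, suppose that $\Psi(z)=0$. By \eqref{semi}, the point $H_k^{-1}z$ is within $2/q_{k+1}\le\kappa_k/q_k$ of the circle. There $H_k$ is the identity, so $z=H_k^{-1}z$. Letting $k\to\infty$, we see that $z$ lies on the circle.

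Let $X$ be a non-empty closed invariant set. Then $\Psi(X)=\T$, so $X$ contains a point $(0,y)$. Let $i\ge0$ be an integer with $i\theta_k\le2\kappa_k/q_k$. Then $iq_k<q_{k+1}$, so (ii) and (a) give
\begin{align*}
f^{iq_k}(0,y)=\lim_{j\to\infty}H_jR^{iq_k}(0,y)=H_k(i\theta_k,y)=\big(i\theta_k,\ y+\varphi_k(i\theta_k)\big).
\end{align*}
As $i$ varies, the numbers $\varphi_k(i\theta_k)$ pass from $0$ to $1$ in steps of size $O(\theta_kq_k/\kappa_k)$. This size tends to $0$, so $X$ contains the whole circle $\Psi^{-1}(0)$. By invariance, it contains $\Psi^{-1}(j\alpha)$ for every $j$.

Let $D$ be an open disc. If $\Psi$ were constant on $D$, the iterates of $D$ would be pairwise disjoint, which is impossible since $f$ preserves area. So $\Psi(D)$ contains an arc, and hence some point $j\alpha$. Thus $X$ meets every disc, and $X=\T^2$.
\end{proof}

\section{Estimating the entropy}\label{sec:ent}

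Let $\eta_k^e$ be the uniform measure on the centres of the channels $C_k^e(c)$, $c\in Y_k$, and put
\begin{align*}
\mu_k=\frac1{2q_k}\sum_{e=0,1}\ \sum_{0\le t<q_k}(f_k^t)_*\eta_k^e.
\end{align*}
Let $\mu$ be the weak limit of a subsequence. Since $f_k\to f$ uniformly and $q_k\to\infty$, the measure $\mu$ is $f$-invariant.

\begin{prop}\label{entropy}
We have $h_\mu\ge0.45\log2/q_0>0$.
\end{prop}

\begin{proof}
Choose a finite partition $\mathcal P$ whose atoms have diameter less than $\delta$ and $\mu$-null boundary. By condition (d), a height $c\in Y_k$ is determined by the two atoms of $\mathcal P_{f_k}^{q_k}$ which contain the centres of $C_k^0(c)$ and $C_k^1(c)$. Therefore
\begin{align*}
\mathsf H_{\eta_k^0}(\mathcal P^{q_k}_{f_k})+\mathsf H_{\eta_k^1}(\mathcal P^{q_k}_{f_k})\ge\log N_k\ge\frac{0.9\,q_k\log2}{q_0}.
\end{align*}
Fix $r>1$. By \eqref{mis} and concavity of entropy, for large $k$,
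\begin{align*}
\frac1r\mathsf H_{\mu_k}(\mathcal P^r_{f_k})\ge\frac{0.45\log2}{q_0}-\frac{2r}{q_k}\log\#\mathcal P.
\end{align*}
Along the subsequence, the law of $(z,f_kz,\dots,f_k^{r-1}z)$ under $\mu_k$ converges weakly to the law of $(z,fz,\dots,f^{r-1}z)$ under $\mu$. Products of atoms of $\mathcal P$ have null boundary for the limit law. Hence the left side converges to $\frac1r\mathsf H_\mu(\mathcal P_f^r)$. Now let $r\to\infty$.
\end{proof}

Theorem \ref{main1} follows from Propositions \ref{minimal} and \ref{entropy} and the variational principle.

\section{Hausdorff and packing dimension}\label{sec:dim}

We compare the measure at two radii: the width $L_k^{-1.1}$ of a channel, and the size $L_k^{-1.7}$ of a cluster of cylinders inside it. We first choose an ergodic measure which gives the clusters enough mass.

\begin{lema}\label{component}
The sets $f^tZ_k$, $0\le t<q_k$, are pairwise disjoint. There is an ergodic component $\nu$ of $\mu$ such that $h_\nu>0$ and $2q_k\nu(Z_k)\to1$.
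\end{lema}

\begin{proof}
The map $H_k$ is the identity on $J_k^0\times\T\supset Z_k$, so \eqref{semi} gives $\Psi(Z_k)\subset[0,1/(2q_k)]\subset I_k$. The first assertion follows from the disjointness of the levels. Moreover, $\Psi$ sends every invariant probability measure $\nu$ to Lebesgue measure, so $2q_k\nu(Z_k)\le1$.

For $j>k$, the measure $\mu_j$ is an average of empirical measures of $j$-blocks. By (iii) and \eqref{fill},
\begin{align*}
\mu_j(Z_k)\ge\frac{n_k}{q_j}\prod_{k<i<j}2n_i\ge\frac1{2q_k}\prod_{i\ge k}(1-22\kappa_i)\ge\frac{1-44\kappa_k}{2q_k}.
\end{align*}
Since $Z_k$ is closed, the same bound holds for $\mu$. Thus the non-negative series $\sum_k(1-2q_k\nu(Z_k))$ has finite integral over the ergodic components $\nu$ of $\mu$, and its terms tend to $0$ for almost every component. By Proposition \ref{entropy}, the components with positive entropy have positive measure.
\end{proof}

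Fix such a measure $\nu$, and let $\Gamma>1$ be a Lipschitz constant for both $f$ and $f^{-1}$.

\begin{lema}\label{hyp}
The measure $\nu$ is hyperbolic, and $\underline d>0$.
\end{lema}

\begin{proof}
The two exponents add up to $0$ because $f$ preserves area. The larger one is at least $h_\nu$ by Ruelle's inequality. Since $B(z,r\Gamma^{-n})\subset\bigcap_{j<n}f^{-j}B(f^jz,r)$, the Brin--Katok formula gives $\underline d\ge h_\nu/\log\Gamma$.
\end{proof}

\begin{prop}\label{gap}
We have $1.7\,\underline d\le1.1\,\overline d$.
\end{prop}

\begin{proof}
Fix $0<s<\min\{1,\underline d,1/\log\Gamma\}$. There are a set $X$ with $\nu(X)\ge1-s/10$ and a number $r_*>0$ such that
\begin{align*}
r^{\overline d+s}\le\nu(B(z,r))\le r^{\underline d-s}\qquad(z\in X,\ r<r_*).
\end{align*}
Let $k$ be large. The sets $f^tZ_k$ with $0\le t\le sq_k$ are disjoint, so one of them satisfies $\nu(f^tZ_k\setminus X)\le1/(10q_k)$. By Lemma \ref{component}, the set $X_k=Z_k\cap f^{-t}X$ then has measure at least $1/(4q_k)$.

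Put $\Theta=L_k^{s\log\Gamma}$. Since $L_k\ge e^{q_k}$, this is a Lipschitz constant for $f^{t}$ and $f^{-t}$. By invariance of $\nu$,
\begin{align}\label{balls}
(r/\Theta)^{\overline d+s}\le\nu(B(z,r))\le(\Theta r)^{\underline d-s}\qquad(z\in X_k,\ r\le w_k).
\end{align}
Here we used that $\Theta w_k<r_*$ for large $k$.

Take a maximal $w_k$-separated subset of $X_k$. The balls of radius $w_k/2$ around its points are disjoint, so by \eqref{balls} it has at most $(2\Theta/w_k)^{\overline d+s}$ points. The balls of radius $w_k$ around these points cover $X_k$.

By (iv), $X_k$ is also covered by $2n_k$ families of closed discs of radius $L_k^{-1.7}<w_k/2$, and the centres in each family are $3w_k$-separated. A ball of radius $w_k$ meets at most one disc of each family. By \eqref{balls}, a disc which meets $X_k$ has measure at most $(3\Theta L_k^{-1.7})^{\underline d-s}$. Therefore
\begin{align*}
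\frac1{4q_k}\le2n_k\big(2\Theta L_k^{1.1}\big)^{\overline d+s}\big(3\Theta L_k^{-1.7}\big)^{\underline d-s}.
\end{align*}
Take logarithms, divide by $\log L_k$ and let $k\to\infty$. Since $\log(q_kn_k)=o(\log L_k)$, we obtain
\begin{align*}
(1.7-s\log\Gamma)(\underline d-s)\le(1.1+s\log\Gamma)(\overline d+s).
\end{align*}
It remains to let $s\to0$.
\end{proof}

Since $17/11>3/2$, Lemma \ref{hyp} and Proposition \ref{gap} prove Theorem \ref{main2}.

\begin{proof}[Proof of Corollary \ref{disc}]
Repeat the construction with $\varphi_k=0$ for all $k$. Everything except Proposition \ref{minimal} remains valid. Now each $H_k$ is the identity outside $\T\times[-\frac18,\frac18]$. So this annulus carries $\nu$, and $f=R$ outside it.

The map $(x,y)\mapsto(y+\frac12)^{1/2}e^{2\pi ix}$ embeds $\T\times[-\frac14,\frac14]$ in the unit disc with constant Jacobian, and conjugates $R$ to the rotation by $2\pi\alpha$. Extending $f$ by this rotation gives the first assertion. For the second, let the angle of rotation decrease smoothly to $0$ near the boundary circle, embed the disc in the surface, and extend by the identity. Smooth embeddings do not change entropy, exponents or local dimensions.
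\end{proof}

\section{Final remarks}

One can see where the construction meets Theorem \ref{classical}. At stage $k$ the derivative is changed by about $\varepsilon$, on a scale of about $L_k^{-1}$, and the expansion obtained in one return is $\varepsilon^2L_k^2$. A H\"older condition would force $\varepsilon$ to be a negative power of $L_k$. A fixed proportion of the Lyapunov exponent would then be lost at every stage.

\begin{que}
Is there a modulus of continuity for $Df$, weaker than every H\"older modulus, under which Theorem \ref{classical} still holds?
\end{que}

Our channels have very small area, so the proof says nothing about the entropy of the area itself.

\begin{que}
Can the area have positive entropy for a minimal area-preserving $C^1$ diffeomorphism of $\T^2$?
\end{que}

The map $f$ preserves both the area and $\nu$. For homeomorphisms, uniquely ergodic examples with positive entropy are given in \cite{BCL07}.

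\begin{que}
Is there a uniquely ergodic $C^1$ surface diffeomorphism with positive entropy?
\end{que}

\end{document}
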